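\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rk}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\bP{\mathbf{P}}
\def\bQ{\mathbf{Q}}
\def\PSL{\mathrm{PSL}}

\begin{document}

\title[Geodesic periods of Maass forms]{Geodesic periods of Maass forms, flat sets and a universal bound for vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we count the closed geodesics of a hyperbolic surface of finite area along which a Maass cusp form has integral zero. We show that there are $O(e^{0.99L})$ of them of length at most $L$. The exponent depends neither on the form nor on the surface. For the modular surface the previous bound, due to Constantinescu and Nordentoft, was $O(e^L/L^{5/4})$. We deduce that the non-vanishing of Rankin--Selberg $L$-values asked for by Michel holds for almost all real quadratic fields, ordered by their units, with a power saving.
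\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\PSL(2,\R)$ be a discrete subgroup of finite covolume and let $\H$ be the upper half plane. By the prime geodesic theorem of Huber and Selberg, the number of closed geodesics $C$ on $\Gamma\backslash\H$ of length $\ell(C)\leq L$ is asymptotic to $e^L/L$. Here and below closed geodesics are primitive and oriented. A Maass cusp form $f$ for $\Gamma$ attaches to each of them the period
$$
P_f(C):=\int_C f(z)\,ds,
$$
taken with respect to hyperbolic length. If $\Gamma$ is cocompact, a Maass cusp form means a non-constant eigenfunction of the Laplacian.

For $\Gamma=\PSL(2,\Z)$ the periods are related to $L$-functions. Let $D>1$ be a fundamental discriminant and let $\varepsilon_D>1$ be the smallest unit of norm one in $\mathbb Q(\sqrt D)$. Every narrow ideal class $\mathfrak a$ gives a closed geodesic $C_{\mathfrak a}$ of length $2\log\varepsilon_D$. Let $f$ be a Hecke--Maass cusp form and let $\chi$ be a character of the narrow class group, with theta series $\theta_\chi$. If the value of $\chi$ at the class of $(\sqrt D)$ equals the sign of $f$, then Waldspurger's formula reads
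\begin{equation}\label{wald}
\Big|\sum_{\mathfrak a}\chi(\mathfrak a)P_f(C_{\mathfrak a})\Big|^2=c_f\sqrt D\,L(f\otimes\theta_\chi,1/2),\qquad c_f>0.
\end{equation}
For the other characters the sum vanishes (cf.\ \cite{Popa}, \cite[\S1]{CN}).

For imaginary quadratic fields, Michel and Venkatesh \cite{MV} used the equidistribution of Heegner points to show that many of the analogous central values are non-zero. Their argument breaks down for real fields. Michel asked whether, for a real field of large class number, at least one of the periods is non-zero (see \cite[\S1]{CN} for the precise question). This leads to the problem of bounding the number of closed geodesics with $P_f(C)=0$.

On compact surfaces it follows from Lalley's central limit theorem \cite{Lalley} that these geodesics have density zero; see also \cite{DM}. For Hecke--Maass forms on the modular surface, Constantinescu and Nordentoft \cite{CN} proved that there are $O(e^L/L^{5/4})$ of length at most $L$. They conjectured a central limit theorem with a rate which would improve this to $O(e^L/L^{3/2})$. Our first theorem gives an exponential saving, with one exponent for all forms and all groups.

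\begin{theorem}\label{main}
Let $\Gamma$ have finite covolume and let $f\neq0$ be a Maass cusp form for $\Gamma$. Then, uniformly in $a\in\mathbb C$,
$$
\#\left\{C:\ \ell(C)\leq L,\ |P_f(C)-a|\leq e^{-L/6}\right\}\ll_{\Gamma,f} e^{\frac{99}{100}L}.
$$
\end{theorem}

The exponent cannot be smaller than $1/2$. Indeed, for each $t\geq3$ the geodesic of the form $x^2-txy+y^2$ is symmetric under $z\mapsto t-\bar z$, so every odd Maass form for $\PSL(2,\Z)$ has period zero along it. The existence of a universal exponent depends on the differential equation of $f$. It fails for the real parts of the periods of holomorphic forms of weight four (Remark \ref{weight4}).

Our second theorem concerns the set $\D(T)$ of fundamental discriminants with $\varepsilon_D\leq T$, which has $\asymp T$ elements. It was shown in \cite{CN} that a positive proportion of them admit a character with non-zero central value. We show that almost all do.

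\begin{theorem}\label{Lvalues}
Let $f$ be a Hecke--Maass cusp form for $\PSL(2,\Z)$. For all but $O_f(T^{99/100})$ of the $D\in\D(T)$ there is a narrow class group character $\chi$ with $L(f\otimes\theta_\chi,1/2)\neq0$. Moreover, for an absolute constant $\delta>0$, there are at least $D^\delta$ such characters for all but $O_f(T^{1-\delta})$ of the $D\in\D(T)$.
\end{theorem}

This settles the averaged form of Michel's question. We do not answer the question for each individual field.

The paper has four further sections. Section 2 contains the notation and an estimate for excursions into the cusps. In section 3 we attach to $f$ a continuous function on each horocycle and study the sets on which it is affine. In section 4 we deduce a bound with an absolute exponent for its level sets. In section 5 we show that periods are almost additive and prove Theorems \ref{main} and \ref{Lvalues}.

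\section{Preliminaries}

\subsection{The geodesic flow}

Let $G=\PSL(2,\R)$ and $Y=\Gamma\backslash G$. We put
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad
u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
$$
The geodesic flow is $g\mapsto ga_t$. We have
$$
n(y)a_t=a_tn(e^{-t}y),\qquad u(x)a_t=a_tu(e^tx),
$$
and, for $xy<1$,
\begin{equation}\label{swap}
n(y)\,u\Big(\frac{x}{1-xy}\Big)\,a_{2\log(1-xy)}=u(x)\,n\Big(\frac{y}{1-xy}\Big).
\end{equation}
Let $X,N,U$ be the left invariant vector fields which generate $a_t,n(y),u(x)$. The Casimir operator $X^2+X+UN$ commutes with them, and on functions of $gi\in\H$ it acts as the hyperbolic Laplacian.

By passing to the real or the imaginary part we may assume that $f$ is real valued. Let $F(g)=f(gi)$. Since $f$ is a cusp form, $F$ and all its derivatives with respect to $X,N,U$ are bounded. For some $\lambda>0$ we have
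\begin{equation}\label{casimir}
UN\phi=-(\lambda+X^2+X)\phi\qquad\mbox{for }\phi=F\mbox{ and for }\phi=NF.
\end{equation}
Implied constants may depend on $\Gamma$ and $f$, and $|E|$ is the Lebesgue measure of a set $E$.

Let $P(z,z')$ be the integral of $f$ along the geodesic segment from $z$ to $z'$ in $\H$. It satisfies $P(\gamma z,\gamma z')=P(z,z')$ for $\gamma\in\Gamma$. Since $f$ is bounded and Lipschitz and the hyperbolic distance $d$ is convex,
\begin{equation}\label{segments}
|P(z,z')-P(w,w')|\ll\big(1+d(z,z')\big)\big(d(z,w)+d(z',w')\big).
\end{equation}

\subsection{Excursions into the cusps}

The next lemma is of a standard type. We prove it with the height functions of \cite{EMM}, used as in \cite{KKLM}.

\begin{lemma}\label{cusp}
There is a compact set $\K\subset Y$ with the following property. For $h$ in any fixed compact subset of $Y$ and $t\geq1$, the set of $x\in[0,1]$ for which the orbit $hu(x)a_\tau$, $0\leq\tau\leq t$, spends time at least $3t/10$ outside $\K$ has measure $O(e^{-t/7})$.
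\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has cusps. Let $H(g)$ be the maximum of $\mathrm{Im}(\sigma^{-1}\gamma gi)$ over $\gamma\in\Gamma$ and the scaling matrices $\sigma$ of the cusps. The function $\log H(g)$ is $1$-Lipschitz in $gi$, and the sets $\{H\leq c\}$ are compact. Let $\beta=0.49$, let $Q=e^T$ be a large integer, and put $g_k=gu(k/Q)a_T$ for $0\leq k<Q$.

If $H(g)\geq H_0$, with $H_0$ large in terms of $T$, then the same $\sigma,\gamma$ give the maximum at $g$ and at all points $gu(x)a_T$, $0\leq x\leq1$. Let $(v_1,v_2)$ be the bottom row of $\sigma^{-1}\gamma g$. Then $H(g)=(v_1^2+v_2^2)^{-1}$ and $H(gu(x)a_T)\leq e^{-T}|v_1+v_2x|^{-2}$. As $2\beta<1$, integration in $x$ gives
$$
\frac1Q\sum_kH(g_k)^\beta\leq c\,e^{-\beta T}H(g)^\beta
$$
with $c$ independent of $T$. Put $H_1=e^{T+1}H_0$ and $H_*=\max(H,H_1)$. If $H(g)<H_0$ then $H_*(g_k)=H_1$ for all $k$. Hence for every $g$
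$$
\frac1Q\sum_kH_*(g_k)^\beta\leq H_1^\beta+c\,e^{-\beta T}H(g)^\beta.
$$
The right side is always at most $(1+c)H_*(g)^\beta$. If $H(g)>e^TH_1$ it is at most $(1+c)e^{-\beta T}H_*(g)^\beta$.

Let $h_j=hu(Q^{-j}\lfloor Q^jx\rfloor)a_{jT}$ and $m=\lceil t/T\rceil$, and let $Z(x)$ be the number of $j<m$ with $H(h_j)>e^TH_1$. Applying these bounds to one digit of $x$ in base $Q$ at a time, we get $\int_0^1e^{\beta TZ(x)}dx\ll(1+c)^m$. The time spent outside $\K=\{H\leq e^{2T+1}H_1\}$ is at most $TZ(x)$. So the set in question has measure $O((1+c)^{t/T}e^{-3\beta t/10})$. Since $3\beta/10>1/7$, the lemma follows for $T$ large.
\end{proof}

We enlarge $\K$ so that it meets every closed geodesic. We denote by $\K'$ the compact set of points of $Y$ whose image in $\Gamma\backslash\H$ is within distance $2$ of the image of $\K$.

\section{Flat sets}

\subsection{A function on each horocycle}

For $g,h\in Y$ and $x\in\R$ define
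\begin{align*}
w(g)&=\int_0^\infty e^{-t}NF(ga_t)\,dt,\\
W_h(x)&=w(hu(x))+\int_{-\infty}^0e^{-t}\big(NF(hu(x)a_t)-NF(ha_t)-xe^t\,UNF(ha_t)\big)\,dt.
\end{align*}
Modulo affine functions, $W_h$ plays the role of the templates of Tsujii \cite{Tsujii}.

We will often use that, if $\phi$ is any derivative of $F$, the $k$-th derivative of $x\mapsto\phi(hu(x)a_t)$ is $O(e^{kt})$. It shows that the integral in the definition of $W_h$ has a uniformly bounded second derivative in $x$. It also shows that $W_h(x)$ is continuous in $(h,x)$ and that
\begin{equation}\label{loglip}
|W_h(x)-W_h(x')|\ll|x-x'|\log\frac1{|x-x'|}
\end{equation}
for $x,x'$ in a bounded set with $|x-x'|\leq 1/2$.

Let $\sigma$ be a compactly supported signed measure on $\R$ which annihilates $1$ and $x$. We put
$$
\Lambda_h(\sigma):=\int W_h\,d\sigma=\int_{-\infty}^\infty e^{-t}\int NF(hu(x)a_t)\,d\sigma(x)\,dt.
$$
If $\sigma'$ is the image of $\sigma$ under $x\mapsto x_0+e^{-\tau}x$, then
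\begin{equation}\label{scaling}
\Lambda_{hu(x_0)a_\tau}(\sigma)=e^\tau\Lambda_h(\sigma').
\end{equation}
We call a set $E\subset\R$ \textit{flat for $h$} if $W_h$ agrees on $E$ with an affine function. Equivalently, $\Lambda_h$ vanishes on all the measures
\begin{equation}\label{three}
(\xi_3-\xi_2)\delta_{\xi_1}+(\xi_1-\xi_3)\delta_{\xi_2}+(\xi_2-\xi_1)\delta_{\xi_3},\qquad \xi_1,\xi_2,\xi_3\in E.
\end{equation}

\begin{lemma}\label{nointerval}
No interval of positive length is flat for any $h$.
\end{lemma}

\begin{proof}
Suppose that an open interval is flat for $h$, and let $I$ be a compact subinterval of positive length. Fix $\sigma$ as above. By \eqref{scaling} we have $\Lambda_g(\sigma)=0$ for $g=hu(x)a_\tau$ with $x\in I$ and $\tau$ large. These points are dense in $Y$, because expanding horocycle arcs equidistribute. Hence $W_g$ is affine for every $g$.

The functions $x\mapsto w(gu(x))$ are then uniformly bounded together with their second derivatives. So $Uw$ exists and is bounded. Differentiating the identity
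$$
w(gu(x))=\int_0^Te^{-t}NF(gu(x)a_t)\,dt+e^{-T}w(ga_Tu(e^Tx))
$$
at $x=0$, we see that $\int_0^TUNF(ga_t)\,dt$ is bounded in $g$ and $T$. By \eqref{casimir} the same holds for $\int_0^TF(ga_t)\,dt$.

On the other hand, write $\lambda=s(1-s)$ with $0<\mathrm{Re}(s)<1$. By the mean value property, $\int_YF(ga_t)F(g)\,dg=\|F\|_2^2\,\varphi(t)$, where
$$
\varphi(t)=\frac2\pi\int_0^\infty(1+x^2)^{s-1}(e^tx^2+e^{-t})^{-s}\,dx
$$
is the spherical function. The substitution $y=e^tx$ shows that $\varphi$ is integrable and that
$$
\int_\R\varphi(t)\,dt=\frac1{2\pi}B\Big(\frac s2,\frac s2\Big)B\Big(\frac{1-s}2,\frac{1-s}2\Big)\neq0,
$$
where $B$ is the beta function. Therefore the mean square of $\int_0^TF(ga_t)\,dt$ grows linearly in $T$, which is a contradiction.
\end{proof}

\subsection{Moving the backward endpoint}

We now show that flatness does not survive a change of the backward endpoint of the geodesics. It may survive to a high order, which we do not control. The dimension bound in the next theorem is the same at every order, and this is the reason why our exponents are absolute.

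\begin{theorem}\label{rigid}
Let $g_0\in G$. There is a Borel set $\cN\subset\R\times\R^4$, which is a countable union of sets of upper box dimension at most $4$, with the following property. If $E\subset\R$ is non-empty, compact, without isolated points and flat for $g_0n(y)$, then $\{\xi\in E^4:(y,\xi)\in\cN\}$ contains a non-empty open subset of $E^4$.
\end{theorem}

\begin{proof}
For $\xi=(\xi_1,\ldots,\xi_4)$ with $\xi_1<\dots<\xi_4$ we define measures $\sigma_{j,\xi}$ which annihilate $1,x,x^2$. Let $\sigma_{0,\xi}$ be the third divided difference at these four points. For $j\geq1$ let $\sigma_{j,\xi}$ be the sum of the measure $x^{j-1}dx$ on $[\xi_1,\xi_2]$ and of the unique combination of point masses at $\xi_1,\xi_2,\xi_3$ which makes the three moments vanish. Put
$$
\Phi_j(y,\xi)=\Lambda_{g_0n(y)}(\sigma_{j,\xi}),\qquad
\partial=\frac{\partial}{\partial y}+\sum_{i=1}^4\xi_i^2\frac{\partial}{\partial\xi_i}.
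$$
The flow of $\partial$ at time $v$ sends $(y,\xi_i)$ to $(y+v,\xi_i/(1-v\xi_i))$. By \eqref{swap} it keeps the forward endpoints $g_0n(y)u(\xi_i)\infty$ fixed.

\medskip
\textbf{Formula for $\partial\Phi_j$.} Fix $(y,\xi)$ and write $h=g_0n(y)$, $\sigma=\sigma_{j,\xi}$. Let $\xi(v)$ be the image of $\xi$ under the flow, and let $\sigma^v$ be the pull back of $\sigma_{j,\xi(v)}$ under $x\mapsto x/(1-vx)$. Its atoms and its interval do not move, and its masses and density are smooth in $v$. Let $\dot\sigma$ be its derivative at $v=0$. Since $\sigma^v$ annihilates $1$ and $x/(1-vx)$, and $\sigma$ annihilates $x^2$, the measure $\dot\sigma$ annihilates $1$ and $x$. By \eqref{swap},
$$
\Phi_j(y+v,\xi(v))=\int_\R e^{-t}\int NF\Big(hu(x)\,n\Big(\frac v{1-vx}\Big)a_{t-2\log(1-vx)}\Big)d\sigma^v(x)\,dt.
$$
The derivative at $v=0$ of the integrand in $t$ is
\begin{equation}\label{terms}
e^{-2t}\int N^2F\,d\sigma+e^{-t}\int 2x\,XNF\,d\sigma+e^{-t}\int NF\,d\dot\sigma,
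\end{equation}
where the functions are evaluated at $hu(x)a_t$. Here $\sigma$ has three vanishing moments, while $x\sigma$ and $\dot\sigma$ have two. By Taylor's formula each term is $O(e^{-|t|})$, locally uniformly in $(y,\xi)$. So the derivative $\partial\Phi_j$ along the flow exists, is continuous, and equals the integral of \eqref{terms} over $t$.

Let $\psi(x)=\sigma((-\infty,x])$. Then $\psi\,dx$ has compact support and annihilates $1$ and $x$. Integration by parts in $x$ and \eqref{casimir} turn the first term of \eqref{terms} into
$$
e^{-t}\int(\lambda+X^2+X)NF\cdot\psi\,dx.
$$
This use of the Casimir operator along horocycles goes back to Ratner \cite{Ratner}. Now $X$ acts as $d/dt$, so integration by parts in $t$ replaces $X$ by $1$. We obtain
\begin{equation}\label{derivative}
\partial\Phi_j(y,\xi)=\Lambda_h\big((\lambda+2)\psi\,dx+2x\sigma+\dot\sigma\big).
\end{equation}

\medskip
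\textbf{Bound for the dimension.} Define
$$
\cN=\bigcup_{j\geq0}\{\Phi_j=0,\ \partial\Phi_j\neq0\}.
$$
Near a point of the $j$-th set take smooth coordinates $(y,x_1,\ldots,x_4)$ in which $\partial$ is the derivative in $y$. On a small box $|\partial\Phi_j|$ is bounded below. By \eqref{loglip}, two zeros of $\Phi_j$ in this box whose $x$-coordinates differ by at most $\varrho$ have $y$-coordinates which differ by $O(\varrho\log(1/\varrho))$. So these zeros are covered by $O(\varrho^{-4}\log(1/\varrho))$ cubes of side $\varrho$. Countably many such boxes suffice.

\medskip
\textbf{Vanishing of the moments.} Let $E$ be as in the statement and $h=g_0n(y)$. Subtracting an affine function from $W_h$, we get a function $W$ which vanishes on $E$. Suppose that the conclusion fails. Since $\partial\Phi_j$ is continuous, we then have for every $j$:
\begin{itemize}
\item[$(*)$] if $\Phi_j(y,\cdot)$ vanishes on all increasing quadruples from $E$, then so does $\partial\Phi_j(y,\cdot)$.
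\end{itemize}
We show by induction on $j\geq0$ that
\begin{equation}\label{moments}
\int_{\xi_1}^{\xi_2}x^jW(x)\,dx=0\qquad\mbox{for all }\xi_1,\xi_2\in E.
\end{equation}

For $j=0$ the measures $\sigma$, $x\sigma$ and $\dot\sigma$ are supported on $E$. So $\Phi_0=0$, and \eqref{derivative} gives $\partial\Phi_0=-(\lambda+2)\int\Psi\,d\sigma$, where $\Psi$ is a primitive of $W$. By $(*)$ all third divided differences of $\Psi$ on $E$ vanish. Hence $\Psi$ agrees on $E$ with a polynomial of degree at most $2$. As $E$ has no isolated points, the derivative of this polynomial agrees on $E$ with $\Psi'=W=0$. So the polynomial is constant, which is \eqref{moments}.

Let $j\geq1$ and assume \eqref{moments} for all smaller exponents. Then $\Phi_j=0$ on quadruples from $E$. The function $\psi$ is $x^j/j$ plus a constant on $(\xi_1,\xi_2)$, constant on $(\xi_2,\xi_3)$, and zero outside $[\xi_1,\xi_3]$. The density of $\sigma^v$ on $[\xi_1,\xi_2]$ is $x^{j-1}(1-vx)^{-j-1}$, so that of $\dot\sigma$ is $(j+1)x^j$. The point masses and the constants contribute nothing to \eqref{derivative}. Therefore
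$$
\partial\Phi_j(y,\xi)=\frac{\lambda+(j+1)(j+2)}{j}\int_{\xi_1}^{\xi_2}x^jW(x)\,dx.
$$
The factor is positive. So $(*)$ gives \eqref{moments} for $\xi_1<\xi_2<\max E$, and the remaining cases follow by continuity.

By \eqref{moments}, $W$ is orthogonal to all polynomials on $[\min E,\max E]$. Hence it vanishes there, contrary to Lemma \ref{nointerval}.
\end{proof}

\begin{rk}\label{weight4}
The real part of the lift to $Y$ of a holomorphic form of weight four satisfies \eqref{casimir} with $\lambda=-2$, so the factor $\lambda+2$ vanishes. For such functions there is no universal exponent. On a compact surface their periods are the derivatives of the lengths $\ell(C)$ along tangent vectors to Teichm\"uller space (cf.\ \cite{Wolpert}). A twist along a simple closed geodesic preserves the lengths of all closed geodesics disjoint from it, and the growth exponent of these tends to $1$ when the simple geodesic is pinched.
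\end{rk}

\section{Non-concentration property}

In this section we show that $w$ is rarely close to a smooth function along a horocycle. The idea is to magnify a counterexample until it becomes a stationary family of flat sets, using the CP-chains of Furstenberg \cite{Furstenberg} (see also \cite{HS}). If these sets have dimension greater than $4/5$, then so does the set of their backward endpoints. This is an elementary instance of the relation between entropy and dimension in \cite{LY}. Together they give a set of dimension greater than $4$, in conflict with Theorem \ref{rigid}.

\begin{theorem}\label{level}
Let $h$ range over a compact subset of $Y$ and let $\eta>0$ be sufficiently small. For every $p\in C^1[0,1]$ such that
\begin{equation}\label{holder}
|p'(x)-p'(x')|\leq(\log\eta)^2\,|x-x'|^{1/2}\qquad(x,x'\in[0,1])
\end{equation}
we have
$$
\big|\{x\in[0,1]:\ |w(hu(x))-p(x)|\leq\eta\}\big|\leq\eta^{1/8}.
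$$
\end{theorem}

\begin{proof}
Suppose that there is a sequence of counterexamples $(h_0,p,\eta)$ with $\eta\to0$. For each of them put $M=\lfloor\log_2(1/\eta)\rfloor$. Remove from the level set those $x$ for which $h_0u(x)a_t$ spends at least $3/10$ of the time interval $[0,M\log2]$ outside $\K$. By Lemma \ref{cusp} the rest still has measure $\gg2^{-M/8}$. So it meets $\gg2^{7M/8}$ dyadic intervals of length $2^{-M}$, and we choose one of its points in each.

Let $\Sigma=\{0,1\}^{\mathbb N}$ and $\pi(\omega)=\sum_{i\geq1}\omega_i2^{-i}$. We write $[\omega_1\ldots\omega_m]$ for cylinder sets. Let $\nu_0$ be the uniform probability measure on the binary expansions of the chosen points.

\medskip
\textbf{A limit distribution.} Consider the compact space of triples $(h,\nu,\omega)$, where $h\in Y\cup\{\infty\}$, $\nu$ is a probability measure on $\Sigma$, and $\omega\in\Sigma$. When $\nu[\omega_1]>0$ we put
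$$
S(h,\nu,\omega)=\big(hu(\omega_1/2)a_{\log2},\ \nu',\ (\omega_2,\omega_3,\ldots)\big),
$$
where $\nu'$ is obtained by conditioning $\nu$ on $[\omega_1]$ and shifting. The point $h=\infty$ stays fixed.

Call a probability measure on triples \textit{adapted} if the conditional law of $\omega$ given $(h,\nu)$ is $\nu$. This property is preserved by $S$, by averages and by weak limits. The map $S$ is defined and continuous almost everywhere for each adapted measure. Hence a subsequence of the measures
\begin{equation}\label{averages}
\frac1M\sum_{j=0}^{M-1}S^j_*(\delta_{h_0}\times\delta_{\nu_0}\times\nu_0)
\end{equation}
converges to an adapted $S$-invariant measure $\bP$. It has the following three properties.

First, the measures \eqref{averages} give mass at least $7/10$ to the closed set $\{h\in\K'\}$. Therefore
\begin{equation}\label{mass}
\bP(h\neq\infty)\geq7/10.
\end{equation}

Second, the integral of $-\log_2\nu[\omega_1]$ against \eqref{averages} telescopes to
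$$
-\frac1M\int\log_2\nu_0[\omega_1\ldots\omega_M]\,d\nu_0(\omega)\geq\frac78-o(1).
$$
For an adapted measure this integral equals that of the continuous function $-\sum_{i=0,1}\nu[i]\log_2\nu[i]$, so it passes to the limit. By the ergodic theorem,
$$
\Delta(h,\nu,\omega)=\lim_{m\to\infty}-\frac1m\log_2\nu[\omega_1\ldots\omega_m]
$$
exists $\bP$-almost everywhere, is $S$-invariant, and satisfies
\begin{equation}\label{entropy}
\int\Delta\,d\bP\geq7/8.
\end{equation}
Since there are only $2^m$ cylinders of length $m$, we have $\Delta\leq1$ almost everywhere.

Third, for $h\neq\infty$ let $\Theta(h,\nu)$ be the mean of $|\Lambda_h|$ on the measures \eqref{three}, where $\xi_1,\xi_2,\xi_3$ are independent with law $\pi_*\nu$. It is bounded and continuous. On the support of the $j$-th term of \eqref{averages}, by \eqref{scaling} and \eqref{holder},
$$
\Theta(h,\nu)\ll2^j\big(4^{-j}+M^22^{-3j/2}+\eta\big).
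$$
The right side tends to zero for $\sqrt M\leq j\leq M-\sqrt M$. It follows that $\bP$-almost everywhere on $\{h\neq\infty\}$ we have $\Theta=0$, so that the support of $\pi_*\nu$ is flat for $h$.

\medskip
\textbf{Bound along the horocycle.} Since $\frac7{10}\cdot\frac45+\frac3{10}<\frac78$, it follows from \eqref{mass} and \eqref{entropy} that there is $b>4/5$ for which the invariant set
$$
\A=\{h\neq\infty,\ \Delta>b\}
$$
has positive measure. For $c\geq1$ let $\A_c$ be the set of triples in $\A$ such that $d(hi,\Gamma i)\leq c$ and $\nu[\omega_1\ldots\omega_m]\leq c\,2^{-bm}$ for all $m$. These sets increase to $\A$.

Choose $c$ and a small coordinate box
$$
\cO=\{\Gamma g_0n(y)u(x_0)a_\tau:\ |y|,|x_0|,|\tau|<\epsilon_0\}
$$
such that $\A_c\cap\{h\in\cO\}$ has positive measure. For $h\in\cO$ with coordinates $(y,x_0,\tau)$, restrict $\nu$ to $\{\omega:(h,\nu,\omega)\in\A_c\}$ and let $\mu_{h,\nu}$ be its image under $\omega\mapsto x_0+e^{-\tau}\pi(\omega)$. Then
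\begin{equation}\label{frostman}
\mu_{h,\nu}(I)\ll|I|^b\qquad\mbox{for all intervals }I.
\end{equation}
By \eqref{scaling} the support of $\mu_{h,\nu}$ is almost surely flat for $g_0n(y)$, and by \eqref{frostman} it has no isolated points. Define a measure on $\R\times\R^4$ by
$$
\bQ=\int_{h\in\cO}\delta_{y(h)}\times\mu_{h,\nu}^{\otimes4}\;d\bP.
$$
Theorem \ref{rigid} gives $\bQ(\cN)>0$. We will show that $\bQ(\cN)=0$.

\medskip
\textbf{Bound across the horocycles.} Fix $b'$ with $4/5<b'<b$. Call a dyadic interval $I$ of length $2^{-m}$ \textit{heavy} if $\bP(h\in\cO,\ y(h)\in I)>2^{-b'm}$. There are at most $2^{b'm}$ heavy intervals. Let $B_m$ be the set of triples in $\A$ for which $h\in\cO$ and $y(h)$ lies in one of them. We claim that $\bP(B_m)\to0$.

Let $c'\geq1$, let $h\in G$ satisfy $d(hi,i)\leq c'$, and let $I$ have left endpoint $y_0$. After $m$ steps the first coordinate of $(h,\nu,\omega)$ becomes $hu(x)a_{m\log2}$, where $x=\sum_{i\leq m}\omega_i2^{-i}$. Suppose that this point lies in $\cO$ and has $y$-coordinate in $I$. Put $g_1=g_0n(y_0)a_{-m\log2}$. Then for some $\gamma\in\Gamma$
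$$
g_1^{-1}\gamma h\,u(x)=n(y')u(x')a_\tau,\qquad y',\tau=O(1),\quad x'=O(2^{-m}).
$$
In particular $g_1^{-1}\gamma h$ is bounded, which leaves $O_{c'}(1)$ possibilities for $\gamma$. For each of them, the point $g_1^{-1}\gamma h\,u(x)\infty$ of the projective line is within $O(2^{-m})$ of $\infty$. This leaves $O(1)$ values of $x$. So only $O_{c'}(1)$ words $\omega_1\ldots\omega_m$ are possible. As $\bP$ is adapted and invariant, we get
$$
\bP(B_m)=\bP(S^{-m}B_m)\leq\bP(\A\setminus\A_{c'})+O_{c'}\big(2^{b'm}2^{-bm}\big).
$$
The claim follows on letting first $m$ and then $c'$ tend to infinity.

The part of $\bQ$ above the heavy intervals has mass at most $\bP(B_m)$. By \eqref{frostman}, a dyadic cube of side $2^{-m}$ above any other interval has mass $O(2^{-(b'+4b)m})$. Since $b'+4b>4$, every set of upper box dimension at most $4$ is $\bQ$-null. Hence $\bQ(\cN)=0$, which is the desired contradiction.
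\end{proof}

\section{Additivity property}

In this section we cut a closed geodesic into three arcs of equal length, and fix one of them. Up to an exponentially small error, the period then depends on the other two through separate terms and one interaction term. Almost additivity of this kind was used for cycle integrals along the Markov tree by Bengoechea and Imamoglu \cite{BI}.

Let $L$ be large and $R=L/6$. For $g_0\in G$, $0\leq x\leq1$ and $0\leq r\leq1/2$ put
\begin{equation}\label{J}
\xi=\frac x{1-xr},\quad\tau=2\log(1-xr),\quad J(x,r)=\int_{-R}^{R+\tau}F(g_0n(r)u(\xi)a_t)\,dt.
\end{equation}
We divide $[0,1/2)$ into equal half open intervals of length $\asymp e^{-2R}$, and call the product of two of them a \textit{square}.

\begin{theorem}\label{additive}
Apart from $O(e^{6L/7})$ exceptions, the closed geodesics with $L-1<\ell(C)\leq L$ can be divided into $O(e^{2R})$ families with the following property. To each family belong an element $g_0$ of a fixed finite set, two functions $A,B$ on $[0,1/2)$, and an injective map from the family to the set of squares, such that
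\begin{equation}\label{addeq}
P_f(C)=J(x,r)+A(x)+B(r)+O(Le^{-R})
\end{equation}
for all $(x,r)$ in the square of $C$.
\end{theorem}

\begin{proof}
The points $g_0n(r)u(\xi)a_t$ with $0<x,r<1/2$ and $|t|<1$ form an open set. We fix finitely many $g_0$ such that these sets cover $\K'$. A point of $C$ in $\K'$ thus gives $g_0$, coordinates $x_C,r_C$, and by \eqref{swap} a lift
$$
z(t)=g_0\,u(x_C)\,n\Big(\frac{r_C}{1-x_Cr_C}\Big)a_t\,i
$$
of $C$ to $\H$. Let $\gamma_C\in\Gamma$ be the element with $\gamma_Cz(t)=z(t+\ell(C))$. It determines $C$.

\medskip
\textbf{Bound for the exceptions.} We discard the geodesics which spend time at least $3L/10$ outside $\K'$. Let $C$ be one of them and let $x\in[x_C,x_C+e^{-L}]$. For $0\leq t\leq L$ the point $g_0u(x)a_ti$ is within distance $2$ of $z(t)$. So $x$ lies in the set of Lemma \ref{cusp}, with $h=g_0$ and $t=L$. Moreover $\gamma_Cg_0i$ is within $O(1)$ of $g_0u(x)a_Li$, so each $x$ arises from $O(1)$ geodesics. Hence we have discarded $O(e^Le^{-L/7})$ geodesics.

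\medskip
\textbf{The families.} On each remaining geodesic there is a point $g$ such that $g$, $ga_{2R}$ and $ga_{-2R}$ lie in $\K'$, because $9L/10<\ell(C)$. We use this point to choose the lift. Then $z(\pm2R)$ are within $O(1)$ of the orbit $\Gamma i$.

For each interval $I$ of our partition, with left endpoint $x_I$, choose elements $\gamma_+(I),\gamma_-(I)\in\Gamma$ such that $\gamma_+(I)i$ and $\gamma_-(I)i$ are orbit points nearest to $g_0u(x_I)a_{2R}i$ and to $g_0n(x_I)a_{-2R}i$ respectively. Let the square of $C$ be the square $I\times I'$ which contains $(x_C,r_C)$, and put
$$
\gamma_+=\gamma_+(I),\qquad\gamma_-=\gamma_-(I'),\qquad\beta=\gamma_+^{-1}\gamma_C\gamma_-.
$$
The points $\gamma_\pm i$ are within $O(1)$ of $z(\pm2R)$. So $\gamma_+\beta i=\gamma_C\gamma_-i$ is within $O(1)$ of $z(4R)$, and $d(i,\beta i)=2R+O(1)$. There are $O(e^{2R})$ such $\beta$. A family consists of the geodesics with given $g_0$ and $\beta$. Within a family the square determines $\gamma_C=\gamma_+\beta\gamma_-^{-1}$, and hence $C$.

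\medskip
\textbf{The period.} Let $z_\beta$ be the midpoint of the segment from $i$ to $\beta i$. Then $\gamma_+z_\beta$ is the midpoint of a segment of length $2R+O(1)$ whose ends are within $O(1)$ of the line $z(\R)$. So it is within $O(e^{-R})$ of that line. For $(x,r)\in I\times I'$ put $z^+=g_0u(x)a_Ri$ and $z^-=g_0n(r)a_{-R}i$. The four points
$$
z^-,\qquad z^+,\qquad\gamma_+z_\beta,\qquad\gamma_Cz^-
$$
are within $O(e^{-R})$ of points $z(t)$, where $t$ equals $-R,R,3R,5R$ up to $O(1)$. By \eqref{segments} and the invariance of $P$,
$$
P_f(C)=P(z^-,z^+)+P(z^+,\gamma_+z_\beta)+P(z_\beta,\beta\gamma_-^{-1}z^-)+O(Le^{-R}).
$$
Within a family the second term is a function $A(x)$ and the third is a function $B(r)$. By \eqref{swap}, the ends of the segment in \eqref{J} are within $O(e^{-R})$ of $z^-$ and $z^+$. So the first term is $J(x,r)+O(Le^{-R})$.
\end{proof}

The case $\alpha=1/6$ of the next theorem proves Theorem \ref{main}, since $95/96<99/100$.

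\begin{theorem}\label{general}
Let $0<\alpha\leq1/6$. Uniformly in $a\in\R$,
$$
\#\left\{C:\ \ell(C)\leq L,\ |P_f(C)-a|\leq e^{-\alpha L}\right\}\ll_\alpha L\,e^{(1-\alpha/16)L}.
$$
\end{theorem}

\begin{proof}
It is enough to count the geodesics with $L-1<\ell(C)\leq L$. Fix a family from Theorem \ref{additive}, and let $E$ be the union of the squares of its members with $|P_f(C)-a|\leq e^{-\alpha L}$. Put $\eta=Le^{-\alpha L}$. We will show that
\begin{equation}\label{goal}
|E|\ll\eta^{1/16}.
\end{equation}
Since a square has area $\asymp e^{-4R}$ and there are $O(e^{2R})$ families, this proves the theorem.

Let $E_r=\{x:(x,r)\in E\}$. Take $r,r'$ such that $\rho=r'-r$ satisfies $|\rho|\geq\eta^{1/2}$. By \eqref{addeq},
\begin{equation}\label{difference}
J(x,r')-J(x,r)+B(r')-B(r)=O(\eta)\qquad(x\in E_r\cap E_{r'}).
\end{equation}
Write $J=J^-+J^+$, by splitting the integral \eqref{J} at $t=\tau$.

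\medskip
\textbf{Bound for $J^-$.} For $t\leq0$, a derivative of the integrand in $x$ produces a factor $O(e^t)$, and a derivative in $r$ produces a factor $O(e^{-t})$. The terms coming from the upper limit $\tau$ are bounded. Hence $\partial_r\partial_x^kJ^-\ll R$ for $k=1,2$. So the first two derivatives in $x$ of $J^-(x,r')-J^-(x,r)$ are $O(|\rho|R)$.

\medskip
\textbf{Expansion of $J^+$.} Let $h=g_0n(r)$ and let $\xi,\tau$ be attached to $(x,r)$ by \eqref{J}. We use $\xi\in[0,1]$ as the variable in place of $x$. This covers the range $0\leq x\leq1/2$, and the change of variable has bounded derivatives in both directions. Put $y(\xi)=\rho/(1-\rho\xi)$. By \eqref{swap},
$$
J^+(x,r')-J^+(x,r)=\int_\tau^{R+\tau}\big(F(hu(\xi)n(y(\xi))a_t)-F(hu(\xi)a_t)\big)\,dt.
$$
The part with $\tau\leq t\leq0$ has first two derivatives $O(|\rho|)$. Extending the rest to $[0,\infty)$ costs $O(e^{-R})$. By Taylor's formula the integral over $[0,\infty)$ equals $y(\xi)w(hu(\xi))+y(\xi)^2V(\xi)$, where
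$$
V(\xi)=\int_0^\infty\!\!\int_0^1(1-\theta)\,e^{-2t}N^2F\big(hu(\xi)a_t\,n(\theta e^{-t}y(\xi))\big)\,d\theta\,dt.
$$
The $k$-th derivative of this integrand is $O(e^{(k-2)t})$ for $k\leq2$. So $V$ and $V'$ are bounded and $|V'(\xi)-V'(\xi')|\ll|\xi-\xi'|^{1/2}$.

\medskip
\textbf{Bound for $|E|$.} We have shown that the left side of \eqref{difference} equals
$$
y(\xi)w(hu(\xi))+y(\xi)^2V(\xi)+q(\xi)+O(e^{-R}),\qquad\mbox{with }q',q''\ll|\rho|R.
$$
Put $p=-yV-q/y$. Since $1/y=1/\rho-\xi$, we have $(q/y)''=q''/y-2q'\ll R$. Hence $|p'(\xi)-p'(\xi')|\ll R|\xi-\xi'|^{1/2}$. By \eqref{difference},
$$
|w(hu(\xi))-p(\xi)|\ll\eta/|\rho|\qquad(x\in E_r\cap E_{r'}).
$$
As $\eta/|\rho|\leq\eta^{1/2}$, the square of its logarithm is $\gg_\alpha L^2$, so \eqref{holder} holds for $L$ large. Theorem \ref{level} gives $|E_r\cap E_{r'}|\ll(\eta/|\rho|)^{1/8}$. For the pairs with $|\rho|<\eta^{1/2}$ we use the trivial bound. By the Cauchy--Schwarz inequality,
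$$
|E|^2\leq\iint|E_r\cap E_{r'}|\,dr\,dr'\ll\eta^{1/2}+\eta^{1/8}\int_{-1/2}^{1/2}|\rho|^{-1/8}\,d\rho\ll\eta^{1/8}.
$$
This is \eqref{goal}.
\end{proof}

For the modular group we can sort the geodesics by their discriminants.

\begin{coro}\label{classes}
Let $\Gamma=\PSL(2,\Z)$, $0<\alpha\leq1/6$ and $\epsilon>0$. For all but $O(T^{1-\alpha/16+\epsilon})$ of the $D\in\D(T)$ we have $D\geq T$, and at least half of the narrow classes $\mathfrak a$ satisfy $|P_f(C_{\mathfrak a})|>T^{-2\alpha}$.
\end{coro}

\begin{proof}
Let $Z=T^{1-\alpha/16}$. We first count the $D\in\D(T)$ with $D\leq Z^2$. Write $\varepsilon_D=(t+v\sqrt D)/2$, so that $t^2-Dv^2=4$. If $v>T^{2/3}$ then $D\ll T^{2/3}$. For each $v\leq T^{2/3}$ we have $t\ll vZ$, and $t$ lies in one of $O(T^\epsilon)$ classes modulo $v^2$. Summing over $v$, we find $O(T^{2\epsilon}(Z+T^{2/3}))$ discriminants.

By the class number formula and Siegel's theorem, each of the other discriminants has $\gg ZT^{-\epsilon}$ narrow classes. By Theorem \ref{general} with $L=2\log T$, there are in total $O(Z^2T^\epsilon)$ classes with $|P_f(C_{\mathfrak a})|\leq T^{-2\alpha}$. So these make up more than half of the classes for only $O(ZT^{2\epsilon})$ discriminants. As $\epsilon$ is arbitrary, the corollary follows.
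\end{proof}

\begin{proof}[Proof of Theorem \ref{Lvalues}]
Let $D$ be a discriminant which is not exceptional in Corollary \ref{classes}, and let $h^+(D)$ be its narrow class number. By the orthogonality of characters and Siegel's theorem,
\begin{equation}\label{parseval}
\sum_\chi\Big|\sum_{\mathfrak a}\chi(\mathfrak a)P_f(C_{\mathfrak a})\Big|^2\geq\frac12h^+(D)^2\,T^{-4\alpha}\gg D^{1-4\alpha-\epsilon}.
\end{equation}
With $\alpha=1/6$, the first assertion follows from \eqref{wald}.

For the second we use the subconvex bound $L(f\otimes\theta_\chi,1/2)\ll_fD^{1/2-\delta_1}$, where $0<\delta_1<1$ is absolute. When $\theta_\chi$ is cuspidal this is the theorem of Harcos and Michel \cite{HM}. When $\chi$ is a genus character the $L$-function is a product of two quadratic twists of $L(f,s)$, and the bound follows from \cite{BHM}. By \eqref{wald}, each term on the left of \eqref{parseval} is therefore $O(D^{1-\delta_1})$. Taking $\alpha=\delta_1/8$, we find $\gg D^{\delta_1/2-\epsilon}$ non-zero terms. The theorem follows with $\delta=\delta_1/200$.
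\end{proof}

\begin{thebibliography}{99}

\bibitem{BI} P. Bengoechea, \"O. Imamoglu, \textit{Cycle integrals of modular functions, Markov geodesics and a conjecture of Kaneko}, Algebra Number Theory 13 (2019).

\bibitem{BHM} V. Blomer, G. Harcos, P. Michel, \textit{A Burgess-like subconvex bound for twisted $L$-functions}, Forum Math. 19 (2007).

\bibitem{CN} P. Constantinescu, A. C. Nordentoft, \textit{Non-vanishing of geodesic periods of automorphic forms}, arXiv:2404.12982.

\bibitem{DM} C. Dilsavor, J. Marshall Reber, \textit{A positive proportion Livshits theorem}, arXiv:2304.01372.

\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \textit{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{Furstenberg} H. Furstenberg, \textit{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

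\bibitem{HM} G. Harcos, P. Michel, \textit{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. 163 (2006).

\bibitem{HS} M. Hochman, P. Shmerkin, \textit{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss, G. Margulis, \textit{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).

\bibitem{Lalley} S. Lalley, \textit{Distribution of periodic orbits of symbolic and Axiom A flows}, Adv. in Appl. Math. 8 (1987).

\bibitem{LY} F. Ledrappier, L.-S. Young, \textit{The metric entropy of diffeomorphisms. II}, Ann. of Math. 122 (1985).

\bibitem{MV} P. Michel, A. Venkatesh, \textit{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, in: Analytic number theory, Clay Math. Proc. 7 (2007).

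\bibitem{Popa} A. Popa, \textit{Central values of Rankin $L$-series over real quadratic fields}, Compos. Math. 142 (2006).

\bibitem{Ratner} M. Ratner, \textit{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{Tsujii} M. Tsujii, \textit{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).

\bibitem{Wolpert} S. Wolpert, \textit{The Fenchel--Nielsen deformation}, Ann. of Math. 115 (1982).

\end{thebibliography}

\end{document}
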